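\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm,algorithm,algpseudocode,enumitem,thm-restate}
\usepackage[colorlinks=true,citecolor=blue,urlcolor=blue,linkcolor=blue]{hyperref}

\title{A Short Proof that Minimum $k$-cut\\ Breaks the $n^k$ Barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\maketitle
\begin{abstract}
He and Li proved that a minimum $k$-cut of a simple graph can be found in $n^{(1-\epsilon)k+O(1)}$ time for an absolute constant $\epsilon>0$. Their proof, like its later refinement by Li and Vaughn, relies on Kawarabayashi-Thorup sparsification, the sharp bounds on near-minimum $k$-cuts, and a parameterized algorithm for small cuts.

We give a short proof that needs none of these. Apart from a global minimum cut routine, it uses only the Nash-Williams--Tutte theorem and fast matrix multiplication. It also gives the running time $n^{(\omega/3)k+O(1)}$, which matches $k$-clique and which He and Li obtained only under a hypothesis.
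\end{abstract}

\section{Introduction}
A \emph{$k$-cut} of an undirected graph $G=(V,E)$ is a partition of $V$ into $k$ nonempty parts. Its \emph{edges} are those that join different parts, and its \emph{size} is their number. The minimum $k$-cut problem asks for a $k$-cut of the least size $\lambda_k$. We write $n=|V|$ and $m=|E|$, and we fix $k\ge2$. Hidden constants may depend on $k$, but every $O(1)$ in an exponent is an absolute constant.

Goldschmidt and Hochbaum~\cite{GH94} showed that the problem is polynomial for each $k$. Random contraction~\cite{KS96} and tree packing~\cite{Tho08} both give time $n^{2k+O(1)}$. Gupta, Lee, and Li~\cite{GLL18} combined tree packing with matrix multiplication to reach an exponent of about $(2\omega/3)k$, where $\omega$ is the matrix multiplication exponent. Li~\cite{Li19} then obtained $n^{(1+o(1))k}$ for simple graphs, and Gupta, Harris, Lee, and Li~\cite{GHLL22} obtained $n^{k+o(1)}$ for all weighted graphs. For simple graphs, He and Li brought the coefficient of $k$ below $1$.

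\begin{theorem}[He and Li~\cite{HL22}]\label{thm:HL}
Minimum $k$-cut on simple graphs has a randomized $n^{(1-\epsilon)k+O(1)}$-time algorithm, for an absolute constant $\epsilon>0$. More precisely, if the problem can be solved in $\lambda_k^{tk}n^{O(1)}$ time, then it can be solved in $n^{ck+O(1)}$ time for $c=\max(\frac t{t+1},\frac\omega3)$.
\end{theorem}

Their proof treats small $\lambda_k$ with the parameterized algorithm of~\cite{LSS20}. For large $\lambda_k$, it adapts the sparsification of Kawarabayashi and Thorup~\cite{KT19}, lists cuts of the sparsified graph using~\cite{GHLL22}, and recovers singleton parts by matrix multiplication. Li and Vaughn~\cite{LV26} recently refined this framework and reached $t=6$, so that $c=6/7$. Since the problem is as hard as $(k-1)$-clique~\cite{Li19}, the natural target is the coefficient $\omega/3$ of the clique algorithm of Ne\v{s}et\v{r}il and Poljak~\cite{NP85}. We prove Theorem~\ref{thm:HL} by reaching this target directly, with one algorithm for all values of $\lambda_k$.

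\subsection{Our Techniques}

We start from the approach of~\cite{GLL18}. If a spanning tree contains $q$ edges of the optimal cut, then the cut is described by $q$ independent choices among about $n$ options. Matrix multiplication searches these in $n^{(\omega/3)q+O(1)}$ time. Tree packing guarantees only $q\approx2k$, so our task is to remove a factor of $2$.

\paragraph{Bundles and Tree Packing}
Measure edge sets in units of $\mu\approx\lambda_k/k$, so that the optimal cut has about $k$ units. In a subgraph that is $2\mu$-edge-connected we can pack $\mu$ trees, and on average they contain one cut edge per unit, which is the rate we want. Elsewhere we take a \emph{bundle} of $\mu$ edges leaving a small vertex set, and contract a random one. We arrange that no edge is in more than $O(\sqrt{\log n})$ bundles. Then, with probability $n^{-o(1)}$, a cut edge is contracted only when its bundle lies almost entirely in the cut. Such a bundle uses up a whole unit of the cut, so the rate is again one per unit.

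\paragraph{Patches and Matrix Multiplication}
Bundles can overlap, so one unit of the cut may be responsible for several tree edges. These edges are all determined by a single bundle, and we group them together.

\begin{definition}[Patches]\label{def:patch}
A \textbf{patch system} for a forest $T$ is a family of at most $2n$ sets of edges of $T$, called \textbf{patches}, each of size $O(\sqrt{\log n})$. It \textbf{captures} an edge set $J$ if $T\cap J$ is contained in the union of at most $\kappa:=k+17$ patches.
\end{definition}

There are only $n^{o(1)}$ ways for a cut to behave on a patch, so a patch costs essentially the same as one tree edge. Dividing the $\kappa$ patches into three groups reduces the search to triangle detection, and gives the following theorem.

\begin{theorem}\label{thm:main}
A minimum $k$-cut of an unweighted multigraph can be found with high probability in $n^{(\omega/3)k+O(1)}m^{O(1)}$ time.
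\end{theorem}

A simple graph has $m\le n^2$, so Theorem~\ref{thm:main} implies both statements of Theorem~\ref{thm:HL}, for every $t$ and with $\epsilon=1-\omega/3>1/5$~\cite{CW90}. Our additive constant in the exponent is large, and for small $k$ the algorithms of~\cite{LV26,Vau26} are faster.

\paragraph{Earlier Ideas}
The work closest to Sections~\ref{sec:forests} and~\ref{sec:patches} is the bound of Cong and Xu~\cite{CX26} on the number of near-minimum $k$-cuts. Our Lemma~\ref{lem:split} is essentially one of their lemmas. They also contract random edges out of small vertex sets before packing trees, and they single out the steps at which almost all available edges lie in the cut. Their process guesses these steps one after another. What we add is the schedule of rounds that keeps each edge in few bundles, and a patch system that is fixed before anything is guessed, as matrix multiplication requires.

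Contracting random outgoing edges was used for edge connectivity in~\cite{GNT20}, and bundles that lie almost entirely in the cut play the role of the islands of~\cite{HL22}. We also use Mader's splitting argument~\cite{Mad72} and Karger's way of listing small cuts~\cite{Kar00}. Section~\ref{sec:cut} is a variant of the reductions to triangle detection in~\cite{NP85,GLL18,HL22}, with a standard random parity test.

\section{Main Algorithm}
If $G$ has at least $k$ components, there is nothing to do. Otherwise we guess $\mu=\lambda_k\ge1$ and replace each edge by $k+7$ parallel copies. For the correct guess, a minimum $k$-cut then has exactly $(k+7)\mu$ edges, and in particular
\begin{equation}
\text{every $k$-cut has at least $(k+7)\mu$ edges.}\tag{$*$}
\end{equation}
From now on, a \emph{bundle} is a set of exactly $\mu$ edges. The algorithm builds $\mu$ forests, gives each a patch system, and searches each for a good cut. A trial with a wrong guess is abandoned if one of its steps fails or exceeds its time bound.

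\begin{algorithm}[H]
\caption{Main Algorithm}\label{alg:main}
\begin{algorithmic}[1]
\State Replace each of the $m$ edges by $k+7$ parallel copies.
\For{$\mu=1,\ldots,m$, with $n$ independent trials for each value}
    \State Build forests $T_1,\ldots,T_\mu$ by Lemma~\ref{lem:forests}.
    \State Build a patch system for each $T_i$ by Lemma~\ref{lem:patches}.
    \State Apply Lemma~\ref{lem:cut} to each $T_i$ and its patch system.
\EndFor
\State Return the smallest $k$-cut found.
\end{algorithmic}
\end{algorithm}

\subsection{Analysis}
Each of the three steps of a trial has its own lemma. The first, proved in Section~\ref{sec:forests}, is the only one that uses $(*)$.

\begin{restatable}{lemma}{Forests}\label{lem:forests}
If $G$ satisfies $(*)$, then in polynomial time we can generate bundles $B_1,\ldots,B_r$ with $r<n$, edges $e_1,\ldots,e_r$, and pairwise disjoint edge sets $F_1,\ldots,F_\mu$ with the following properties.
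\begin{enumerate}[label=(\alph*)]
\item The bundle $B_j$ is determined by $e_1,\ldots,e_{j-1}$, and $e_j$ is then chosen uniformly at random from $B_j$.
\item Each $T_i:=\{e_1,\ldots,e_r\}\cup F_i$ is a spanning forest of $G$ with fewer than $k$ trees.
\item On every run, each edge lies in $B_j$ for at most $D=O(\sqrt{\log n})$ indices $j$.
\end{enumerate}
\end{restatable}

The second, proved in Section~\ref{sec:patches}, applies to any small edge set, whether or not it is a cut.

\begin{restatable}{lemma}{Patches}\label{lem:patches}
From the output of Lemma~\ref{lem:forests}, we can compute a patch system for each $T_i$ in polynomial time. For any fixed set $J$ of at most $(k+7)\mu$ edges, one of these systems captures $J$ with probability at least $n^{-o(1)}$.
\end{restatable}

The third, proved in Section~\ref{sec:cut}, recovers a captured cut.

\begin{restatable}{lemma}{Cut}\label{lem:cut}
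Given a spanning forest $T$ with fewer than $k$ trees and a patch system for $T$, a randomized $n^{(\omega/3)k+O(1)}m^{O(1)}$-time algorithm returns either a $k$-cut or nothing. If the system captures the edges of a $k$-cut $C$, then with probability at least $2^{-k}$ the algorithm returns a $k$-cut no larger than $C$.
\end{restatable}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $J$ be the edge set of a minimum $k$-cut after the edges are copied. For the correct $\mu$, condition $(*)$ holds and $|J|=(k+7)\mu$. By the three lemmas, each trial with this $\mu$ finds a minimum $k$-cut with probability at least $2^{-k}n^{-o(1)}$. Hence one of the $n$ trials succeeds with high probability. Algorithm~\ref{alg:main} makes at most $nm^2$ calls to Lemma~\ref{lem:cut}, and the rest of its work is polynomial.
\end{proof}

\section{Building the Forests}\label{sec:forests}
We begin with the construction of the bundles and forests.

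\Forests*

A graph is \emph{$\theta$-connected} if all its $2$-cuts have at least $\theta$ edges; this includes the graph with one vertex. We write $\partial X$ for the set of edges with exactly one endpoint in $X$. Contraction keeps parallel edges and discards loops. Contracting edges, or identifying any vertices, creates no new cuts, so it preserves both $(*)$ and $\theta$-connectivity. We use the following classical theorem.

\begin{theorem}[Nash-Williams~\cite{NW61}, Tutte~\cite{Tut61}; see~\cite{RT85} for an algorithm]\label{thm:NW}
A $2\mu$-connected multigraph has $\mu$ edge-disjoint spanning trees, and they can be found in polynomial time.
\end{theorem}

\subsection{Splitting and Growing}

\paragraph{Splitting.}
To \emph{$\theta$-split} a vertex set $X$, start with $X$ as the only piece. While the subgraph induced by some piece has a $2$-cut with fewer than $\theta$ edges, replace that piece by the two sides. This takes polynomial time using a minimum cut algorithm~\cite{SW97}. Whenever there are $p$ pieces, at most $(p-1)\theta$ edges join different pieces. At the end, every piece induces a $\theta$-connected subgraph.

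\begin{lemma}\label{lem:split}
In a graph satisfying $(*)$, if $|\partial X|<8\mu$, then $\mu$-splitting $X$ gives fewer than $k$ pieces.
\end{lemma}
\begin{proof}
Otherwise, stop when there are $k$ pieces, and add all vertices outside $X$ to one of them. This is a $k$-cut with at most $(k-1)\mu+|\partial X|<(k+7)\mu$ edges.
\end{proof}

\paragraph{Growing.}
All bundles come from the following procedure $\textsc{Grow}(K,s)$, where $K$ is a $\mu$-connected graph and $s\ge2$. Start with each vertex of $K$ in its own group. While there are at least two groups and some group has fewer than $s$ vertices, do the following.
\begin{enumerate}
\item Let $Y$ be a smallest group. Choose $\mu$ edges of $K$ leaving $Y$ as the next bundle $B_j$. These exist because $K$ is $\mu$-connected.
\item Choose $e_j\in B_j$ uniformly at random, and merge the two groups it joins.
\end{enumerate}
Finally, contract each group to a vertex.

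\begin{claim}\label{clm:grow}
A call to $\textsc{Grow}(K,s)$ puts each edge in at most $2\lceil\log_2s\rceil$ bundles.
\end{claim}
\begin{proof}
Whenever the group of a vertex is chosen as $Y$, it has fewer than $s$ vertices and then at least doubles in size. This happens at most $\lceil\log_2s\rceil$ times for each endpoint of the edge.
\end{proof}

\subsection{The Contraction Algorithm}
Let $\ell=\lceil\sqrt{\log_2n}\,\rceil$ and $L=2^{\ell+1}$. The sets $F_i$ are initially empty, and all choices other than those of the $e_j$ are made by a fixed deterministic rule.

\begin{algorithm}[H]
\caption{Forest Construction}\label{alg:forests}
\begin{algorithmic}[1]
\State $\mu$-split $V$, and choose one \emph{root} in each piece.
\State Let $H$ be $G$ with all roots identified.
\While{$H$ has more than one vertex}
    \If{some $X\subseteq V(H)$ has $k\le|X|\le L$ and $|\partial X|<8\mu$}\label{line:test}
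        \State $\mu$-split $X$, and let $K$ be a largest piece. \Comment{local round}
        \State Run $\textsc{Grow}(H[K],L)$.
    \Else
        \State Run $\textsc{Grow}(H,k)$. \Comment{global round}
        \While{$2\mu$-splitting $V(H)$ gives a piece $K$ with $|K|\ge2$}
            \State Find $\mu$ edge-disjoint spanning trees of $H[K]$.
            \State Add the $i$-th tree to $F_i$ for each $i$, and contract $K$.
        \EndWhile
    \EndIf
\EndWhile
\end{algorithmic}
\end{algorithm}

By Lemma~\ref{lem:split}, there are fewer than $k$ roots. Every vertex lies in a $\mu$-connected piece with a root, so $H$ is $\mu$-connected at the start, and hence throughout. In a local round, Lemma~\ref{lem:split} and $|X|\ge k$ give $|K|\ge2$. Since $|K|\le L$, the round contracts all of $K$ to one vertex. Global rounds make much faster progress.

\begin{lemma}\label{lem:rounds}
There are at most $\ell$ global rounds.
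\end{lemma}
\begin{proof}
Suppose a global round starts with $N$ vertices and ends with $N'\ge2$. At its end, $2\mu$-splitting leaves only single vertices, so there are fewer than $2\mu N'$ edges. Thus more than $N'/2$ vertices have degree less than $8\mu$.

Each such vertex was formed from a set $X$ of the $N$ starting vertices with $|\partial X|<8\mu$. The call to $\textsc{Grow}(H,k)$ ensures that $|X|\ge k$. Since the test on line~\ref{line:test} failed, $|X|>L$. These sets are disjoint, so $N'<2N/L=N/2^\ell$. As $n\le2^{\ell^2}$, fewer than $\ell$ global rounds can end with two or more vertices.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:forests}]
Property (a) holds by construction. Every set that we contract is spanned by a tree of new edges of $T_i$: either the edges $e_j$ that formed a group, or the $i$-th tree of a packing. Hence $T_i$ is a spanning tree of the initial graph $H$. In $G$, it is a spanning forest with one tree per root. This proves (b) and $r<n$. The $F_i$ are disjoint because the edges of a packing disappear when it is contracted.

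For (c), an edge that is put in a bundle during a local round disappears at the end of that round. So each edge takes part in at most one local round and at most $\ell$ global rounds. By Claim~\ref{clm:grow}, we may take
\[ D=2(\ell+1)+2\ell\lceil\log_2k\rceil=O(\sqrt{\log n}). \]

Every round shrinks $H$, so for the running time it remains to implement line~\ref{line:test}. Double every edge of $H$, and pack $\mu$ spanning trees by Theorem~\ref{thm:NW}. A set $X$ with $|\partial X|<8\mu$ has fewer than $16\mu$ boundary edges after doubling. Some tree therefore contains at most $15$ of them, and these tree edges determine $X$ up to complement. It suffices to try all sets of at most $15$ edges in each tree.
\end{proof}

\section{Finding the Patches}\label{sec:patches}
Next we turn the bundles into patches.

\Patches*

For a bundle $B$ among $B_1,\ldots,B_r$, define
\[ P_i(B)=(F_i\cap B)\cup\Big\{e_j:\ |B_j\cap B|\ge\frac{\mu}{2k\kappa}\Big\}. \]
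The patches of $T_i$ are its single edges, together with the sets $P_i(B)$ for which $|F_i\cap B|\le\kappa^2$. There are at most $2n$ of them. By property (c), $\sum_j|B_j\cap B|\le D\mu$, so each patch has at most $\kappa^2+2k\kappa D=O(\sqrt{\log n})$ edges.

Now fix $J$. Call a bundle \emph{forced} if more than $(1-\frac1{2k})\mu$ of its edges lie in $J$. Call step $j$ a \emph{mistake} if $e_j\in J$ although $B_j$ is not forced. The two claims below prove Lemma~\ref{lem:patches}.

\begin{claim}
With probability at least $(2k)^{-2D(k+7)}=n^{-o(1)}$, there are no mistakes.
\end{claim}
\begin{proof}
Let $p_j$ be the probability that step $j$ is a mistake, given $e_1,\ldots,e_{j-1}$. Then $p_j\le1-\frac1{2k}$, and on every run
\[ \sum_jp_j\le\sum_j\frac{|B_j\cap J|}\mu\le\frac{D|J|}{\mu}\le D(k+7). \]
By the concavity of $\log(1-p)$, we have $1-p\ge(2k)^{-2p}$ for $0\le p\le1-\frac1{2k}$. Let $Z_j=0$ if step $j$ is a mistake and $Z_j=(2k)^{2p_j}$ otherwise, with $Z_j=1$ for $j>r$. Each $Z_j$ has expectation at least $1$ given the earlier steps, so $\mathbb E[Z_1\cdots Z_n]\ge1$. This product is zero if there is a mistake, and it never exceeds $(2k)^{2D(k+7)}$.
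\end{proof}

\begin{claim}
If there are no mistakes, then the patch system of some $T_i$ captures $J$.
\end{claim}
\begin{proof}
Start with $U=\emptyset$. While some bundle has at least $(1-\frac1k)\mu$ edges in $J\setminus U$, call it a \emph{seed} and add its edges to $U$. Let $s$ be the final number of seeds. Then $s(1-\frac1k)\mu\le|J\cap U|\le(k+7)\mu$, so $\frac sk\le\frac{k+7}{k-1}\le9$, and
\[ s+\frac{|J\setminus U|}\mu\ \le\ k+7+\frac sk\ \le\ \kappa-1. \]
In particular, $|U|\le s\mu\le\kappa\mu$. Since $F_1,\ldots,F_\mu$ are disjoint, averaging gives an index $i$ with
\[ |F_i\cap(J\setminus U)|+\frac{|F_i\cap U|}\kappa\ \le\ \frac{|J\setminus U|}\mu+\frac{|U|}{\kappa\mu}\ \le\ \kappa-s. \]
Thus $|F_i\cap U|\le\kappa^2$, so $P_i(B)$ is a patch for every seed $B$. Take these $s$ patches, and the at most $\kappa-s$ single edges of $F_i\cap(J\setminus U)$. Together they cover $F_i\cap J$.

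It remains to cover each $e_j\in J$. As there are no mistakes, $B_j$ has more than $(1-\frac1{2k})\mu$ edges in $J$. Fewer than $(1-\frac1k)\mu$ of them lie outside $U$, because the selection of seeds has stopped. So $B_j$ has more than $\frac\mu{2k}$ edges in $U$, and hence at least $\frac\mu{2k\kappa}$ edges in a single seed $B$. This means that $e_j\in P_i(B)$.
\end{proof}

\section{Finding the Cut}\label{sec:cut}
The last step is the reduction to triangle detection.

\Cut*

\begin{proof}
Encode $C$ as a function $x:V\to\mathbb Z^k$, where $x(v)$ is the $a$-th standard basis vector if $v$ is in the $a$-th part. We write $x$ as a sum of three functions from a short list, and then search over all such sums.

\emph{The list.}
Root each tree of $T$, and let $\chi_v$ be the indicator function of the descendants of $v$, including $v$. Let $\Delta_v=x(v)$ if $v$ is a root, and $\Delta_v=x(v)-x(\mathrm{parent}(v))$ otherwise. By telescoping,
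\[ x=\sum_{v\in V}\Delta_v\chi_v. \]
Here $\Delta_v\in\{-1,0,1\}^k$, and $\Delta_v=0$ unless $v$ is a root or its parent edge is an edge of $C$.

Let $\mathcal Y$ be the list of all functions $\sum_{v\in A}d_v\chi_v$ with $d_v\in\{-1,0,1\}^k$, where $A$ consists of the roots and the lower endpoints of the edges in at most $\lceil\kappa/3\rceil$ patches. Each such $A$ has size $O(\sqrt{\log n})$, so
\[ |\mathcal Y|\le(2n+1)^{\lceil\kappa/3\rceil}\cdot 2^{O(\sqrt{\log n})}=n^{k/3+O(1)}. \]
If $C$ is captured, divide its patches into three groups of at most $\lceil\kappa/3\rceil$, and assign each nonzero term $\Delta_v\chi_v$ to one group whose set $A$ contains $v$. This gives $x=y_1+y_2+y_3$ with $y_1,y_2,y_3\in\mathcal Y$.

\emph{The objective.}
For $z:V\to\mathbb Z^k$, define
\[ Q(z)=\sum_{uv\in E}\|z(u)-z(v)\|^2+(2m+1)\sum_{v\in V}\varphi(z(v)), \]
where $\varphi(w)=(\sum_aw_a-1)^2+\sum_aw_a(w_a-1)$. On $\mathbb Z^k$, the function $\varphi$ is zero at the standard basis vectors and at least $1$ elsewhere. So $Q(z)\le2m$ exactly when $z$ encodes a partition into $k$ possibly empty parts. In that case, $Q(z)$ is twice the number of edges between parts.

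To exclude empty parts, choose $R\subseteq V$ uniformly at random, and let $\pi(z)=\sum_{v\in R}z(v)\bmod2$. Call $z$ \emph{valid} if $Q(z)\le2m$ and $\pi(z)=(1,\ldots,1)$. A valid $z$ encodes a $k$-cut, since each of its parts meets $R$. The parts of $C$ are disjoint and nonempty, so $x$ is valid with probability $2^{-k}$. It therefore suffices to minimize $Q$ over the valid sums $y_1+y_2+y_3$ with $y_1,y_2,y_3\in\mathcal Y$.

\emph{The search.}
Let $g(y,y')=Q(y+y')-Q(y)$. Since $Q$ is a polynomial of degree two,
\[ Q(y_1+y_2+y_3)=Q(0)+g(y_1,y_2)+g(y_2,y_3)+g(y_3,y_1). \]
Functions in $\mathcal Y$ have entries of absolute value at most $n$, so $g$ takes integer values of absolute value $O(mn^3)$. Enumerate the three values of $g$ above and the three vectors $\pi(y_1),\pi(y_2),\pi(y_3)$. There are polynomially many choices, and each determines both the value of $Q$ and whether the sum is valid.

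For each valid choice, form a tripartite graph whose $i$-th class consists of the members of $\mathcal Y$ with the chosen vector $\pi(y_i)$. Join two members of different classes if they have the chosen value of $g$. The triples that realize the choice are exactly the triangles of this graph, and one matrix product finds a triangle if there is one. We return the cut given by the best triangle found, if any. The total time is $|\mathcal Y|^{\omega+o(1)}(nm)^{O(1)}=n^{(\omega/3)k+O(1)}m^{O(1)}$.
\end{proof}

\end{document}
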